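\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}

\title[Scalar curvature integrals on K\"ahler manifolds]{Ricci potentials and
scalar curvature integrals on K\"ahler manifolds with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on a complete K\"ahler manifold with nonnegative Ricci curvature,
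the class $K_M+\frac{n+1}{t}[\omega]$ is pseudoeffective for every $t$ below the
Seshadri constant. The K\"ahler class may be transcendental. We then show that the
integral of the scalar curvature over $B(o,r)$ is at most
$C\min\{r^{2n-2},\operatorname{Vol}B(o,r)\}$. Thus the averages of the scalar curvature
stay bounded, and Yau's question on its total integral has a positive answer for all
K\"ahler manifolds. The main tool is the energy of auxiliary Monge-Amp\`ere
obstacle problems with a moving pole.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

By the Cohn-Vossen inequality, a complete noncompact surface with nonnegative
curvature has total curvature at most $2\pi$. Yau \cite[Problem 9]{Yau} asked for an
analogue in higher dimensions. For the scalar curvature $S$, the question is whether
\begin{equation}\label{yau}
\limsup_{r\to\infty}\ r^{2-m}\int_{B(o,r)}S<\infty
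\end{equation}
on every complete noncompact $m$-manifold with nonnegative Ricci curvature.
We prove this for K\"ahler manifolds, in a form which is stronger when the volume
grows slowly. We write $|E|$ for the volume of a set $E$.

\begin{theorem}\label{main}
Let $(M,\omega)$ be a complete noncompact K\"ahler manifold of complex dimension
$n\geq2$ with nonnegative Ricci curvature, and let $o\in M$. There is a constant $C$,
depending on $(M,\omega,o)$, such that
\[
\int_{B(o,r)}S\leq C\min\{r^{2n-2},|B(o,r)|\}\qquad\text{for all }r>0.
\]
If moreover
\begin{equation}\label{growth}
\sup_{r>0}\ r^{2-2n}|B(o,r)|=\infty,
\end{equation}
then $\int_{B(x,r)}S\leq C_nr^{2n-2}$ for all $x\in M$ and $r>0$, where $C_n$ depends
only on $n$.
\end{theorem}

Petrunin \cite{Pet} proved \eqref{yau} for nonnegative sectional curvature. Shi and Yau
\cite{SY} treated K\"ahler manifolds with bounded, pinched, nonnegative bisectional
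curvature, and Yang \cite{Yang} gave counterexamples to the corresponding question for
higher symmetric functions of the Ricci tensor. For general Riemannian manifolds
\eqref{yau} is false: Hao and Zhu \cite{HZ} and Xu \cite{Xu1} found counterexamples on
$\RR^3$ with positive Ricci curvature and zero asymptotic volume ratio. On noncollapsed
balls with a Ricci lower bound, an $L^1$ bound for $S$ was proved by Liu and
Sz\'ekelyhidi \cite{LS} for polarized K\"ahler manifolds, by Jiang and Liu \cite{JL} for
all K\"ahler manifolds, and by Xu \cite{Xu2} for Riemannian manifolds. These results
give \eqref{yau} when the volume growth is maximal, with a constant depending on the
volume ratio. Theorem \ref{main} needs no volume assumption, and for maximal volume
growth it removes the dependence on the volume ratio.

The bound by $|B(o,r)|$ comes from an estimate for the whole Ricci form $\rho$. We use
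$dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ and $\rho=-dd^c\log\det(g_{i\bar j})$.
Call $t>0$ \emph{admissible} if there is an $\omega$-plurisubharmonic ($\omega$-psh)
function $u\leq0$ on $M$ with $u=t\log|z|^2+O(1)$ near the center of some chart.
Every small $t$ is admissible, as one sees by cutting off $t\log|z|^2$. The supremum
$\varepsilon(\omega)\in(0,\infty]$ of the admissible numbers is the Seshadri constant
of $\omega$, maximized over the points of $M$.

\begin{theorem}\label{potential}
Let $(M,\omega)$ be a complete K\"ahler manifold with nonnegative Ricci curvature, and
let $t$ be admissible. Then there is an $\omega$-psh function $b\leq0$,
$b\not\equiv-\infty$, such that
\[
\omega+dd^cb\geq\frac{t}{n+1}\,\rho .
\]
\end{theorem}

The constant is attained on $\mathbb{CP}^n$. For an ample line bundle, statements of this
kind follow from H\"ormander's estimate, as in Demailly's work \cite{Dem}. Here there is
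no line bundle, and $b$ takes the place of the logarithm of a Bergman kernel.

\begin{corollary}\label{average}
Under the same assumptions on $M$,
\[
\limsup_{r\to\infty}\fint_{B(o,r)}S\leq\frac{C_n}{\varepsilon(\omega)}.
\]
In particular, the scalar curvature cannot tend to infinity at infinity.
\end{corollary}

The value $b(x)$ is a renormalized energy at equilibrium, in the sense of Berman and
Boucksom \cite{BBo}, of an obstacle with a deep well at $x$. Its plurisubharmonicity is
analogous to Yamaguchi's theorem on the Robin constant \cite{Yam}. Under \eqref{growth}
we show that a well at a typical point carries the largest possible Monge-Amp\`ere
mass. This plays the role of the lower bound of Ein, K\"uchle and Lazarsfeld \cite{EKL}
for Seshadri constants at very general points. We then use the convexity of the
K-energy, due to Berman and Berndtsson \cite{BB} (see also \cite{CLP}), along the geodesic
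from $\omega$ to such a well. The link between envelopes with a pole and geodesics comes
from the work of Ross and Witt Nystr\"om \cite{RWN}. We do not obtain a dimensional
constant when \eqref{growth} fails.

Section 2 contains the estimates for envelopes. Theorem \ref{potential} and Corollary
\ref{average} are proved in section 3. Section 4 treats wells at typical points, and
section 5 completes the proof of Theorem \ref{main}. The appendix constructs the smooth
approximations and the geodesics.

\section{Envelopes with compact support}

Throughout, $M$ is connected and complete, and $\rho\geq0$. We normalize so that on $\CC^n$ the
form $\omega=dd^c|z|^2$ has distance $|z-z'|$. We put $\Delta=\tr_\omega dd^c$ and
$S=\tr_\omega\rho$, and we integrate against $\omega^n$. These choices only change
dimensional constants. Then $|B(x,r)|\leq r^{2n}$, and $\Delta d(x,\cdot)^2\leq n$ in the
sense of distributions. We use the Bishop-Gromov inequality and the Cheeger-Colding
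cut-off functions \cite{CC}: these equal $1$ on $B(x,r/2)$, have compact support in $B(x,r)$,
and have Laplacian bounded by $C_nr^{-2}$. We also use the weak Harnack and mean value
inequalities \cite{SC}. For $f\geq0$ on $B(x,2r)$ and $A\geq0$, they read
\begin{align}
\Delta f\leq A\quad&\Longrightarrow\quad \fint_{B(x,r)}f\leq C_n\Big(\inf_{B(x,r)}f+Ar^2\Big),\label{harnack}\\
\Delta f\geq -A\quad&\Longrightarrow\quad f(x)\leq C_n\Big(\fint_{B(x,r)}f+Ar^2\Big).\label{mean}
\end{align}

Let $\cP$ be the set of bounded $\omega$-psh functions with compact support. For
$u\in\cP$ and a closed $(1,1)$-form $\alpha$, put $\omega_u=\omega+dd^cu$,
$\MA(u)=\omega_u^n$ and
\[
E(u)=\frac1{n+1}\sum_{j=0}^n\int u\,\omega_u^j\wedge\omega^{n-j},\qquad
E_\alpha(u)=\sum_{j=0}^{n-1}\int u\,\alpha\wedge\omega_u^j\wedge\omega^{n-1-j}.
\]
Integration by parts in $\cP$ produces no boundary terms. So, as on a compact manifold
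(see \cite{GZ} for Bedford-Taylor theory), $\MA(u)-\omega^n$ has total mass zero, the
comparison principle holds, and $E$ is increasing and concave with derivative $\MA$.
We also recall the local inequality
\begin{equation}\label{contact}
\mathbf 1_{\{u=v\}}\MA(u)\leq\mathbf 1_{\{u=v\}}\MA(v)\qquad\text{for bounded $\omega$-psh }u\leq v.
\end{equation}

An \emph{obstacle} is a continuous function $h$ with compact support which does not
change sign. Let $P(h)$ be the largest $\omega$-psh function below $h$. Its
Monge-Amp\`ere measure is carried by $\{P(h)=h\}$. Clearly $P(h)\in\cP$ if $h\geq0$,
and we will see that the same holds if $h\leq0$. The functional
\[
W(h)=-E(P(h))
\]
is decreasing and convex. The concavity of $E$ gives
\begin{equation}\label{variation}
\int(h-h')\,\MA(P(h))\leq W(h')-W(h)\leq\int(h-h')\,\MA(P(h')).
\end{equation}
The next two statements are proved in the appendix.

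\begin{lemma}\label{smooth}
Let $h$ be a smooth obstacle with $P(h)\in\cP$ and $\Delta h\leq nD$. There are smooth
functions $\psi_k\to P(h)$, converging uniformly, with the sign of $h$ and supported in
any given neighborhood of $\supp h\cup\supp P(h)$, such that $\omega_{\psi_k}>0$. The
densities $F_k=\omega_{\psi_k}^n/\omega^n$ satisfy $F_k\leq(1+D)^n+o(1)$ on $M$, and
$F_k\leq1+o(1)$ outside each neighborhood of $\supp h$. In particular
$\MA(P(h))\leq(1+D)^n\omega^n$.
\end{lemma}

\begin{proposition}\label{geodesic}
Let $\psi\in C_c^\infty(M)$ be of one sign, with $\omega_\psi>0$ and
$\omega_\psi^n=F\omega^n$. There is a continuous compactly supported function $v$, called
the \emph{velocity} of $\psi$, such that $\min\psi\leq v\leq\psi$, $\int v=E(\psi)$, and:
\begin{enumerate}[(i)]
\item $\Delta v\leq\max\log F$;
\item $-\int vS\leq\int F\log F-E_\rho(\psi)$;
\item for $a\geq0$, we have $v(y)\geq-a$ if and only if there is an $\omega$-psh function
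$U\leq\min\{0,\psi+a\}$ with $U(y)=0$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{peak}
There is $c_n>0$ with the following property. For every ball $B(y,r)$ there is $p\in\cP$,
supported in this ball, with $0\leq p\leq p(y)=c_nr^2$ and $p\geq\frac{15}{16}c_nr^2$ on
$B(y,r/4)$.
\end{lemma}

\begin{proof}
First let $r=1$, and let $f$ be a cut-off function for $B=B(y,1)$. By Lemma \ref{smooth},
$\MA(P(\epsilon f))\leq(1+C\epsilon)\omega^n$ for $0<\epsilon<1$. This measure has the same mass
on $B$ as $\omega^n$, so the two differ by at most $C\epsilon|B|$ in total variation.
Integrating \eqref{variation} in $\epsilon$, we get
\[
E(P(\epsilon f))\geq\epsilon\int f-C\epsilon^2|B|.
\]
Take an approximation $\psi$ of $P(\epsilon f)$ from Lemma \ref{smooth}, with error at most
$\epsilon^2$ and support in $B$, and let $v$ be its velocity. Then
$g=\epsilon f+\epsilon^2-v$ satisfies $g\geq0$, $\fint_Bg\leq C\epsilon^2$ and
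$\Delta g\geq-C\epsilon$. By \eqref{mean} on balls of radius $\lambda\leq1/4$,
\[
g\leq C(\epsilon^2\lambda^{-2n}+\epsilon\lambda^2)\quad\text{on }B(y,1/4).
\]
Choose $\lambda$, and then $\epsilon=c_n$, so that this is at most $\epsilon/16$. Then
$P(\epsilon f)\geq\epsilon f-g\geq\frac{15}{16}\epsilon$ on $B(y,1/4)$.

Now let $r_j=4^{-j}r$. By scaling there are $q_j\in\cP$, supported in $B(y,r_j)$, with
$0\leq q_j\leq c_nr_j^2$ and $q_j\geq\frac{15}{16}c_nr_j^2$ on $B(y,r_{j+1})$. Put $p_0=q_0$.
Define $p_j=\max\{p_{j-1},q_j+c_n(r^2-r_j^2)\}$ on $B(y,r_j)$, and $p_j=p_{j-1}$ elsewhere.
Since $p_{j-1}\geq c_n(r^2-r_j^2)$ on $B(y,r_j)$, we have $p_j\in\cP$. Take for $p$ the upper
semicontinuous regularization of $\sup_jp_j$.
\end{proof}

Let $h\leq0$ be an obstacle and $c_nr^2\geq\sup|h|$. If $d(y,\supp h)\geq r$, then
$p-c_nr^2\leq h$, so $P(h)(y)=0$. Thus $P(h)\in\cP$ for every obstacle. By uniform
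approximation of $h$, the function $P(h)$ is always continuous. Moreover the conclusions of
Lemma \ref{smooth} hold, with supports in a fixed compact set, whenever $\Delta h\leq nD$
in the sense of distributions. To see this, smooth $h$ by the heat flow, cut it off near
$\supp h$, and take a diagonal sequence.

Our main obstacles are the \emph{wells}
\[
h^t_{x,s}=\min\{0,(e^s-1)d(x,\cdot)^2-ts\},\qquad s,t>0.
\]
They satisfy $\Delta h^t_{x,s}\leq n(e^s-1)$, so
\begin{equation}\label{density}
\MA(P(h^t_{x,s}))\leq e^{ns}\omega^n.
\end{equation}
We normalize Lelong numbers by $\nu(\log|z|^2,0)=1$.

\begin{lemma}\label{lelong}
There is a constant $L_n$ such that if $u\leq0$ is $\omega$-psh on $M$, $u(y)=0$ and
$d(x,y)\leq r$, then $\nu(u,x)\leq L_nr^2$.
\end{lemma}

\begin{proof}
We may assume $r=1$. Let $B=B(x,1)$ and $0<t'<\nu(u,x)$. For large $s$ we have
$u\leq h^{t'}_{x,s}$, so $u_0=P(h^{t'}_{x,s})$ vanishes at $y$. By \eqref{harnack},
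$\fint_{B(x,2)}|u_0|\leq C_n$. Put $g=P(-\theta u_0)$ with $0<\theta<1$. Since
$0\leq g\leq\theta|u_0|$ and $\Delta g\geq-n$, inequality \eqref{mean} on small balls shows that
$g<c_n/4$ on $B$ for a suitable $\theta=\theta(n)$. Let $p$ be given by Lemma \ref{peak} for
$B$. Then $B(x,1/4)\subset\{g<p/2\}\subset B$, and the comparison principle gives
\[
\MA(g)(B)\geq2^{-n}|B(x,1/4)|.
\]
The function $U=\frac12(g+\theta u_0)\leq0$ satisfies $\omega_U\geq\frac12\omega_g$, and
$\MA(g)$ is carried by $\{U=0\}$. Hence \eqref{contact} gives
\begin{equation}\label{fat}
|B\cap\{U=0\}|\geq4^{-n}|B(x,1/4)|.
\end{equation}

Let $t=\theta t'/4$. On $B$ we have $U\leq\frac\theta2h^{t'}_{x,s}+c_n$, so
$U\leq h^t_{x,s}$ for large $s$. Approximate $P(h^t_{x,s})$ by a smooth $\psi$ with error at
most $1$ and $\log F\leq ns+1$, and let $v$ be its velocity. By Proposition
\ref{geodesic}, the function $f=v+ts+1$ satisfies $f\geq0$, $f(x)\leq2$ and
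$\Delta f\leq ns+1$, and $f\geq ts$ on $\{U=0\}$. Now \eqref{harnack} and \eqref{fat} give
$ts\leq C_n(s+1)$. This bounds $t$, and hence $t'$.
\end{proof}

\section{Construction of the Ricci potential}

By a \emph{chart} we mean a polydisc $Q=\{\|z\|<2\}$, where $\|z\|=\max_j|z_j|$, together with
coordinates and a potential $\phi$ of $\omega$ defined near $\overline Q$. Put
$Q'=\{\|z\|<1\}$. If $H$ is continuous on $\overline Q$ and $H>\phi$ on $\partial Q$, let
\[
[H]=\min\{0,H-\phi\}\ \text{ on }Q,\qquad [H]=0\ \text{ outside }Q.
\]
If $H$ is psh, then \eqref{contact} gives
\begin{equation}\label{contact2}
\MA(P[H])\leq(dd^cH)^n\ \text{ on }\{[H]<0\},\qquad \MA(P[H])\leq\omega^n\ \text{ elsewhere}.
\end{equation}

\begin{lemma}\label{family}
Let $H_\zeta(z)=\min_i\{|w_i(\zeta,z)|^2+c_i(\zeta)\}$, with finitely many holomorphic
$\CC^n$-valued maps $w_i$ and harmonic functions $c_i$ of $\zeta$ in a domain of $\CC$.
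Assume $H_\zeta>\phi$ on $\partial Q$. Then $W[H_\zeta]$ is subharmonic in $\zeta$.
\end{lemma}

\begin{proof}
The function is continuous, so it suffices to prove the mean value inequality on a closed
disc, say the unit disc $\overline{\mathbb D}$. Let $\Phi$ be the largest $\omega$-psh function on
$\mathbb D\times M$ below $[H_\zeta]$, and put $\underline u=P(\min_\zeta[H_\zeta])$. Then
$\underline u\leq\Phi_\zeta\leq0$, so the slices $\Phi_\zeta$ have a common compact support.

The measure $(\omega+dd^c\Phi)^{n+1}$ is carried by the sets where $\Phi=0$ or
$\Phi+\phi=|w_i|^2+c_i$. Since $\omega^{n+1}=0$ and $(dd^c|w_i|^2)^{n+1}=0$, it vanishes by
\eqref{contact}. Integration along $M$ gives
\[
(n+1)\,dd^c_\zeta E(\Phi_\zeta)=\int_M(\omega+dd^c\Phi)^{n+1}=0.
\]
So the upper semicontinuous function $E(\Phi_\zeta)$ equals a harmonic function almost
everywhere, and is at least as large everywhere.

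Let $|\zeta_0|=1$ and $\delta>0$. For large $L$, the function
$P[H_{\zeta_0}]-\delta+L(\operatorname{Re}(\zeta\bar\zeta_0)-1)$ lies below $[H_\zeta]$. Hence
$\Phi_\zeta\geq\max\{P[H_{\zeta_0}]-2\delta,\underline u\}$ for $\zeta$ near $\zeta_0$, and so
$\liminf_{\zeta\to\zeta_0}E(\Phi_\zeta)\geq-W[H_{\zeta_0}]$. Therefore
$-W[H_0]\geq E(\Phi_0)\geq-\fint_{\partial\mathbb D}W[H_\zeta]$.
\end{proof}

The Euclidean value of the energy of a well is governed by
\[
\kappa(t)=\frac{t^{n+1}}{n+1}=\int_{\CC^n}(t-|w|^2)_+\,(dd^c|w|^2)^n.
\]

\begin{lemma}\label{upper}
We have $W(h^t_{x,s})\leq\kappa(t)s$. The mass of $\MA(P(h^t_{x,s}))$ on $\{h^t_{x,s}<0\}$
is at most $2^{n+1}t^n$.
\end{lemma}

\begin{proof}
By \eqref{variation}, \eqref{density} and Bishop's inequality, the upper right derivative
of $W(h^t_{x,s})$ in $s$ is at most
\[
\int(t-e^sd(x,\cdot)^2)_+\,e^{ns}=\int_0^te^{ns}\big|B(x,\sqrt{\lambda e^{-s}})\big|\,d\lambda\leq\kappa(t).
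\]
Also $W(h^t_{x,s})\to0$ as $s\to0$. This proves the first claim. If $m$ is the mass, then
\eqref{variation} gives $tsm\leq W(h^{2t}_{x,s})-W(h^t_{x,s})\leq\kappa(2t)s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{potential}]
Fix a chart. For $x\in Q'$, $A\in GL_n(\CC)$, $c\in\RR$ and large $s$, put
\[
\cR_s(x,A,c)=W\big[|w|^2+c-ts\big]-\kappa(t)s,\qquad w=e^{s/2}A(z-x).
\]
By \eqref{variation} and \eqref{contact2}, $\cR_s$ decreases in $s$, to a limit
$\cR\in[-\infty,\infty)$. By Lemma \ref{family}, $\cR(\cdot,I,0)$ is psh or identically
$-\infty$.

We claim that
\begin{equation}\label{frame}
\cR(x,A,c)=\cR(x,I,0)-t^nc-\kappa(t)\log|\det A|^2.
\end{equation}
Let $(A_\lambda,c_\lambda)$, $0\leq\lambda\leq1$, be a smooth path. Traverse it slowly, by taking
$s=s_0+L\lambda$ with $L$ large. The $s$-derivative of $|w|^2+c_\lambda-ts$ is
$|w|^2-t+q_\lambda(w)/L$, where
$q_\lambda(w)=2\operatorname{Re}\langle A_\lambda'A_\lambda^{-1}w,w\rangle+c_\lambda'$. So the upper
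right derivative of $\cR_s(x,A_\lambda,c_\lambda)$ in $s$ is at most
\[
\int_{\CC^n}\Big(t-|w|^2-\frac{q_\lambda}L\Big)_+-\kappa(t)=-\frac1L\int_{|w|^2\leq t}q_\lambda+O(L^{-2}),
\]
where the integrals are taken against $(dd^c|w|^2)^n$. Since
$\int_{|w|^2\leq t}w_i\bar w_j=\kappa(t)\delta_{ij}$, the last integral is the
$\lambda$-derivative of $\kappa(t)\log|\det A_\lambda|^2+t^nc_\lambda$. Integrate in $s$, and let
$L\to\infty$ and then $s_0\to\infty$. We find that $\cR+t^nc+\kappa(t)\log|\det A|^2$ is no larger at
the end of the path than at its start. The path is arbitrary, so \eqref{frame} follows.

Choose $A_x$ so that $|A_x\xi|$ is the length of $\xi\in T_xM$. Then
$|\det A_x|^2=\det g_{i\bar j}(x)$ and $d(x,z)^2=|A_x(z-x)|^2+O(|z-x|^3)$. The obstacle
defining $\cR_s(x,A_x,\phi(x))$ therefore differs from $h^t_{x,s}$ by $O(s^{3/2}e^{-s/2})$.
Both obstacles are supported in a ball on which their envelopes have Monge-Amp\`ere mass
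$O(s^n)$. By \eqref{variation} and \eqref{frame},
\[
b(x):=t^{-n}\lim_{s\to\infty}\big(W(h^t_{x,s})-\kappa(t)s\big)
=t^{-n}\cR(x,I,0)-\phi(x)-\frac t{n+1}\log\det g_{i\bar j}(x).
\]
The first expression does not depend on the chart, and it is nonpositive by Lemma
\ref{upper}. The second shows that either $b\equiv-\infty$ on $M$, or
$\omega+dd^cb\geq\frac t{n+1}\rho$.

It remains to find a point where $b$ is finite. Let $u$ be as in the definition of
admissibility, and take a small chart centered at its pole. For $0\leq a\leq t$ put
$h_a=[e^s|z|^2-as]$. We have $\frac atu-C\leq h_a$, with $C$ independent of $a$ and of large
$s$. So $\tilde P=P(h_a)+\phi$ satisfies $\tilde P\geq-C_1$ on $\{|z|=1\}$, where we may take
$C_1\geq\sup|\phi|$. Also $\tilde P\leq1-as$ on $\{|z|^2=e^{-s}\}$. Suppose that
$a'=a-(C_1+2)/s$ is positive, and put
\[
V=a'\max\{\log|z|^2,-s\}-C_1.
\]
Then $V\leq\tilde P$ on $\{|z|=1\}$. The measure $(dd^cV)^n$ has mass $a'^n$ and is carried by
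$\{\tilde P<V\}\subset\{P(h_a)<0\}$. By the comparison principle in the unit ball,
$\MA(P(h_a))$ has mass at least $a'^n$ on $\{h_a<0\}$. Integrating \eqref{variation} in $a$ gives
$W(h_t)\geq\kappa(t)s-C$. Hence $\cR(0,I,0)>-\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{average}]
Let $t$ be admissible, and choose $x$ with $b(x)>-\infty$. For large $r$, \eqref{harnack} gives
$\fint_{B(o,2r)}|b|\leq C_n(|b(x)|+r^2)$. Multiply the inequality
$\frac t{n+1}S\leq n+\Delta b$ by a cut-off function for $B(o,2r)$ and integrate by parts.
This gives $t\fint_{B(o,r)}S\leq C_n(1+|b(x)|r^{-2})$.
\end{proof}

\section{Wells at typical points}

We now show that under \eqref{growth} the energy bound of Lemma \ref{upper} is
asymptotically an equality at most points.

\begin{proposition}\label{full}
Assume \eqref{growth} and $n\geq2$. For every chart and every $t>0$, the functions
$x\mapsto\ell^{-1}W(h^t_{x,\ell})$ converge to $\kappa(t)$ in measure on $Q'$ as $\ell\to\infty$.
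\end{proposition}

\begin{proof}
Write $z=(z_1,z')$. Condition \eqref{growth} does not depend on $o$, so we take $o\in Q$.
Choose $r\geq\operatorname{diam}Q$ such that $\Lambda=16L_nr^2$ satisfies $\Lambda>4t$ and
\[
|B(o,r)|>2t\Lambda^{n-1}.
\]
Fix a small $\eta>0$. Constants $C$ may depend on the chart, $t$ and $\Lambda$, but not on
$\eta$ or on the parameters chosen later. ``Most points'' means all points of $Q'$ outside
a set of Lebesgue measure at most $C\eta$.

\smallskip\noindent\emph{Step 1: anisotropic poles.}
For $p\in Q'$ and $\tau>0$, consider
\[
H_{p,\tau}=\max\{2t\log|z_1-p_1|^2,\ \Lambda\log\|z'-p'\|^2,\ -\tau\}+1+\sup|\phi|.
\]
Its Monge-Amp\`ere mass is $2t\Lambda^{n-1}$. Since $\MA(P[H_{p,\tau}])-\omega^n$ has total mass
zero, \eqref{contact2} gives $|\{P[H_{p,\tau}]<0\}|\leq2t\Lambda^{n-1}$. So the zero sets of these
envelopes in $\overline{B(o,r)}$ are nonempty. They are compact and decrease in $\tau$.
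Hence $u_p=\lim_{\tau\to\infty}P[H_{p,\tau}]\leq0$ vanishes somewhere in $\overline{B(o,r)}$,
and $\nu(u_p,p)\leq\Lambda/4$ by Lemma \ref{lelong}. The function $u_p(y)$ is Borel in $(p,y)$.

Consider Kiselman's directional Lelong numbers \cite{Kis}
\[
k_p(\gamma)=\lim_{\sigma\to\infty}-\frac1\sigma\sup\{u_p(z):|z_1-p_1|^2=e^{-\gamma\sigma},\ \|z'-p'\|^2\leq e^{-\sigma}\}.
\]
The function $k_p$ is concave, the convergence is locally uniform in $\gamma>0$, and the limit is
unchanged if the supremum is replaced by the mean. We have $k_p(\gamma)\leq\gamma\nu(u_p,p)\leq\Lambda/2$
for $1\leq\gamma\leq2$, and $k_p(\Lambda/2t)\geq\Lambda$. By concavity, $k_p'\geq t$ on $(1,2)$.
By Fubini's theorem we can fix $\gamma\in(1,2)$ such that $k_p'(\gamma)$ exists for almost every $p$.
Put $\tilde u_p=(t/k_p'(\gamma))u_p$. This function is again $\omega$-psh and nonpositive.

\smallskip\noindent\emph{Step 2: moving the center.}
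Put $s=\gamma\sigma$, $\ell=\delta s$ and $w_1=e^{s/2}(z_1-p_1)$. Expand $k_p$ to first order
at $\gamma$. If $\delta$ is small and then $s$ is large, we obtain for most $p$ a constant
$c\leq\Lambda s$ such that $f=\tilde u_p+\phi+c$ has the following properties on
$\{\|z'-p'\|^2\leq e^{-\sigma}\}$:
\begin{itemize}
\item $f\leq t\log|w_1|^2$ when $e^{-\ell/\eta}\leq|w_1|^2\leq e^\ell$;
\item the mean of $t\log|w_1|^2-f$ over $\{|w_1|^2=e^{-\ell}\}$ is at most $\eta^2\ell$.
\end{itemize}
For $x\in Q'$ put
\[
w=e^{s/2}(z-x),\qquad\TT=\{|w_1|^2=\dots=|w_n|^2=e^{-\ell}\}.
\]
Take $x=p+(0,\xi)$ with $\|\xi\|^2\leq e^{-\sigma}/4$. Since $\gamma>1$ and $\delta$ is small, the
polydisc $\{\|w\|^2\leq e^\ell\}$ lies in $\{\|z'-p'\|^2\leq e^{-\sigma}\}$. The nonnegative quantity
$\fint_\TT(t\log|w_1|^2-f)$ has mean at most $4^{n-1}\eta^2\ell$ over $\xi$. So it exceeds
$\eta\ell$ for a proportion at most $4^{n-1}\eta$ of the $\xi$. By Fubini's theorem there is one
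$\xi$ for which it is at most $\eta\ell$ for most $p$. As $\xi$ is small, the corresponding
points $x$ make up most of $Q'$.

We repeat Steps 1 and 2 for each coordinate, with the same $\delta$ and $s$. For most $x$ we
get $\omega$-psh functions $u_1,\dots,u_n\leq0$ on $M$ and constants $c_j\leq\Lambda s$ such that
$f_j=u_j+\phi+c_j$ satisfies
\begin{equation}\label{divisor}
f_j\leq t\log|w_j|^2\ \text{ on }\{\|w\|^2\leq e^\ell,\ |w_j|^2\geq e^{-\ell/\eta}\},
\qquad\fint_\TT f_j\geq-(t+\eta)\ell.
\end{equation}

\smallskip\noindent\emph{Step 3: a small well inside a deep one.}
Fix such an $x$. For $0\leq a\leq t$ define
\[
H^a_\tau=\min\{e^\tau|z-x|^2,\ e^{\tau+\ell}|z-x|^2-a\ell\}-\Lambda\tau .
\]
We claim that, for large $s$,
\begin{equation}\label{gain}
W[H^t_s]-W[H^0_s]\geq(\kappa(t)-C\sqrt\eta)\ell.
\end{equation}
The set $\{[H^a_s]<0\}$ lies in $\{\|w\|^2\leq e^\ell\}$. There
$f_j\leq t\max\{\log|w|^2,-\ell\}$, by \eqref{divisor} and the maximum principle. Since
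$a\log y\leq y+C$ for $y>0$, it follows that
\[
\frac at\max\{u_j+c_j,-t\ell\}-\Lambda s-C\leq[H^a_s]\quad\text{on }M.
\]
Hence $\tilde P=P[H^a_s]+\phi+\Lambda s$ satisfies
\begin{equation}\label{Pbounds}
\tilde P\geq\frac at\max\{f_j,-t\ell\}-C_1\ \text{ on }Q,\qquad\tilde P\leq n-a\ell\ \text{ on }\TT,
\end{equation}
for every $j$ and some $C_1\geq0$. Put
\[
G_j=\max\{f_j-t(1-2\eta)\log|w_j|^2,\ -t\ell\}.
\]
By \eqref{divisor}, $G_j=-t\ell$ near $\{|w_j|^2=e^{-\ell/\eta}\}$. Extend it by this constant
to smaller $|w_j|$. Then $G=\sum_jG_j$ is psh on $\{\|w\|^2<e^\ell\}$. On $\{\|w\|\leq1\}$ it is
bounded, each $G_j$ is nonpositive, and $\fint_\TT G\geq-C\eta\ell$. For $a>\sqrt\eta$ put
\[
V=(a-\sqrt\eta)\max\{\log\|w\|^2,-\ell\}+G-C_1.
\]
At a point with $\|w\|=|w_j|=1$ we have $G\leq G_j=\max\{f_j,-t\ell\}\leq0$. So $V\leq\tilde P$ on
$\{\|w\|=1\}$ by \eqref{Pbounds}. On $\TT$ we have $\tilde P<V$ wherever
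$G>n+C_1-\sqrt\eta\,\ell$, and this holds on a proportion at least $1-C\sqrt\eta$ of $\TT$. The
measure $(dd^cV)^n$ dominates $(a-\sqrt\eta)^n$ times the Haar probability measure of $\TT$.
By the comparison principle in $\{\|w\|<1\}$,
\[
\int_{\{\tilde P<V\}}\MA(P[H^a_s])\geq(1-C\sqrt\eta)(a-\sqrt\eta)^n.
\]
This mass is carried by contact points with $\tilde P<0$. At such points the second entry in
$H^a_s$ is the smaller one, so the obstacle decreases at rate $\ell$ as $a$ increases.
Integrating \eqref{variation} in $a$ gives \eqref{gain}.

\smallskip\noindent\emph{Step 4: removing the deep well.}
Fix $\tau_0>0$, independent of $x$ and $\ell$, such that $H^a_\tau>\phi$ on $\partial Q$ for
$\tau\geq\tau_0$, and $e^{\tau_0}|z-x|^2\geq d(x,z)^2$ on $Q$. By Lemma \ref{family} with
$\tau=\operatorname{Re}\zeta$, both $W[H^0_\tau]$ and $W[H^t_\tau]$ are convex in $\tau\geq\tau_0$.

The monotonicity of $\cR_s$ in section 3 did not use admissibility. It shows that
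$W[H^0_\tau]$ and $W[H^0_\tau-\tau]$ are $O(\tau)$. Let
$\mu(x)=\lim_{\tau\to\infty}W[H^0_\tau]/\tau\geq0$, which does not depend on $\ell$. For
$\theta=t\ell/\tau<1$ we have
\[
[H^0_\tau]\geq[H^t_\tau]\geq[H^0_\tau-t\ell]\geq(1-\theta)[H^0_\tau]+\theta[H^0_\tau-\tau].
\]
So, for fixed $\ell$, the difference $W[H^t_\tau]-W[H^0_\tau]$ is bounded as $\tau\to\infty$.
By convexity the slope of $W[H^t_\tau]$ never exceeds $\mu(x)$. For large $s$ and most $x$ we
have $W[H^0_s]\geq\mu(x)s-\eta\delta s$. Together with \eqref{gain}, this gives
\[
W[H^t_{\tau_0}]\geq W[H^t_s]-\mu(x)s\geq(\kappa(t)-C\sqrt\eta)\ell.
\]

Finally put $t_1=t/(1-2\eta)$. For large $\ell$ we have
$[H^t_{\tau_0}]\geq[H^0_{\tau_0}]+(1-\eta)h^{t_1}_{x,\ell}$. By the convexity of $W$,
\[
W[H^t_{\tau_0}]\leq W(h^{t_1}_{x,\ell})+\eta\,W\big(\eta^{-1}[H^0_{\tau_0}]\big),
\]
and the last term is bounded independently of $\ell$ and $x$. By \eqref{variation} and the mass
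bound in Lemma \ref{upper}, $W(h^{t_1}_{x,\ell})\leq W(h^t_{x,\ell})+C\eta\ell$. Thus
$W(h^t_{x,\ell})\geq(\kappa(t)-C\sqrt\eta)\ell$ for all large $\ell$ and most $x$. Since $\eta$ is
arbitrary, Lemma \ref{upper} finishes the proof.
\end{proof}

\section{Application to the total scalar curvature}

\begin{proof}[Proof of Theorem \ref{main}]
Corollary \ref{average} gives $\int_{B(o,r)}S\leq C|B(o,r)|$ for all $r$. If \eqref{growth} fails,
this proves the theorem. So assume \eqref{growth}, and fix any ball $B$ of radius $r$. We must
show that $\int_BS\leq C_nr^{2n-2}$.

Put $t=10L_nr^2$ and take a chart $Q\subset B$. By Theorem \ref{potential} there are $\beta>0$
and an $\omega$-psh function $b\leq0$ with $\rho\leq\beta(\omega+dd^cb)$. By Proposition \ref{full}
we can choose points $x_s\in Q'$ such that, as $s\to\infty$,
\[
W(h^t_{x_s,s})=\kappa(t)s+o(s),\qquad b(x_s)\geq-C.
\]
From now on $C$ is independent of $s$. Write $h=h^t_{x_s,s}$ and $P=P(h)$, and let $m$ be the
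mass of $\MA(P)$ on $\{h<0\}$. For $t'<t$, \eqref{variation} and Lemma \ref{upper} give
$(t-t')sm\geq W(h)-\kappa(t')s$. Hence $m\geq t^n-o(1)$.

The three circles theorem for $P+\phi$ gives
\begin{equation}\label{three}
P\leq C+t\max\{\log|z-x_s|^2,-s\}\qquad\text{for }|z-x_s|\leq1.
\end{equation}
So the set $\{P=h<0\}$ lies in a ball $B_s=\{e^s|z-x_s|^2\leq C\}$, on which $P\leq C-ts$.
It follows that
\begin{equation}\label{Eomega}
-E_\omega(P)=(n+1)W(h)+\int P\,\MA(P)\leq t^{n+1}s-(ts-C)m\leq o(s).
\end{equation}

Let $\psi_k\leq0$ be the approximations of $P$ given by Lemma \ref{smooth}, with densities $F_k$.
From $\rho\leq\beta(\omega+dd^cb)$ and an integration by parts,
\[
-\beta^{-1}E_\rho(\psi_k)\leq-E_\omega(\psi_k)+\int|b|\,(F_k-1).
\]
For fixed $s$, the $F_k$ are uniformly bounded and $F_k\omega^n\to\MA(P)$. By \eqref{contact} and
\eqref{density}, the last integral has a limit which is at most $e^{ns}\int_{B_s}|b|$. This is
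bounded, by $b(x_s)\geq-C$ and the sub-mean value inequality. Lemma \ref{smooth} also gives
\[
\limsup_{k\to\infty}\int F_k\log F_k\leq ns\,\MA(P)(\supp h)\leq ns\,(m+|\supp h|).
\]
Take $k=k(s)$ large, so that also $|\psi_k-P|\leq1$, and let $v_s\leq0$ be the velocity of
$\psi_k$. By Proposition \ref{geodesic}(ii), Lemma \ref{upper} and \eqref{Eomega},
\begin{equation}\label{final}
\int(-v_s)S\leq n2^{n+1}t^ns+o(s).
\end{equation}

We claim that $v_s\leq-ts/2$ on $B$ for large $s$. Otherwise Proposition \ref{geodesic}(iii)
gives, along a sequence $s\to\infty$, $\omega$-psh functions
$U_s\leq\min\{0,h+1+ts/2\}$, each vanishing somewhere in $B$. As in \eqref{three},
$U_s\leq C+\frac t2\max\{\log|z-x_s|^2,-s\}$ for $|z-x_s|\leq1$. A subsequence converges in
$L^1_{\rm loc}$ to an $\omega$-psh function $U\leq0$. By Hartogs' lemma, $U$ vanishes somewhere in
$\overline B$. It has Lelong number at least $t/2=5L_nr^2$ at a point of $\overline B$. This
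contradicts Lemma \ref{lelong}.

Since $S\geq0$, the claim and \eqref{final} give $\frac{ts}2\int_BS\leq n2^{n+1}t^ns+o(s)$.
Letting $s\to\infty$, we obtain $\int_BS\leq n2^{n+2}(10L_n)^{n-1}r^{2n-2}$.
\end{proof}

\appendix
\section{Existence of the approximations and the geodesics}

We use the theorem of Guan and Li \cite[Theorem 1.1]{GL}. It says that on a compact K\"ahler
manifold with smooth boundary, not necessarily pseudoconvex, the Dirichlet problem for the
Monge-Amp\`ere equation with smooth positive right-hand side $F(y,u)$ has a smooth solution
if it has a smooth admissible subsolution with the same boundary values. If $M$ is compact,
the arguments below apply with no lateral boundary and no cut-off functions, and the
Aubin-Yau theorem solves the first equation.

\begin{proof}[Proof of Lemma \ref{smooth}]
We use Berman's approximation of envelopes \cite{Ber}. Let $K=\supp h\cup\supp P(h)$. Take a
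cut-off function $\chi$ equal to $1$ near $K$ and supported in the given neighborhood, and a
smooth bounded domain $\Omega\supset\supp\chi$. Given a small $\delta>0$, regularization \cite{BK}
and Dini's theorem give $w\in C^\infty(\overline\Omega)$ with $\omega_w>0$ and $P(h)-\delta\leq w<h$.
For large $\beta$, $w$ is a subsolution of
\[
\omega_u^n=e^{\beta(u-h)}\omega^n .
\]
If $h\geq0$, then $0$ is also a subsolution. Solve the equation on $\Omega$ with boundary values
$0$ if $h\geq0$, and $w$ otherwise. By the maximum principle and the arithmetic-geometric mean
inequality, $u$ has the sign of $h$, $u\geq w$, and $e^{\beta(u-h)}\leq(1+D)^n$.

Outside $\supp h$ we thus have $u\leq C/\beta$. On small coordinate balls there, compare $u$
with the supersolution $C'\beta^{-1}|z|^2+C''\beta^{-2}$. This gives $u\leq C\beta^{-2}$ locally
uniformly in $\Omega\setminus\supp h$. Near $\supp d\chi$ we have $u\geq-\delta$. Comparison with
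$-C'\delta|z|^2-C''\beta^{-1}$, and then with $-C'\beta^{-1}|z|^2-C''\beta^{-2}$, gives
$u\geq-C\beta^{-2}$ there.

For $y\in\supp d\chi$, the function $\tilde u(z)=\beta u(y+\beta^{-1/2}z)$ is therefore $O(1/\beta)$ on
the unit ball. It solves $\log\det(g_{i\bar j}+\tilde u_{i\bar j})-\log\det g_{i\bar j}=\tilde u$.
Savin's theorem \cite{Sav} states that, for a smooth elliptic equation which has the solution $0$
and is uniformly elliptic near it, solutions small in $C^0$ are small in $C^2$ on a smaller
ball. So $u\to0$ in $C^2$ on $\supp d\chi$ as $\beta\to\infty$. Hence $\psi=\chi u$ satisfies
$\omega_\psi>0$ and the required density bounds. Since $\psi\leq h+C/\beta$, we have
$P(h)-\delta\leq\psi\leq P(h)+C/\beta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{geodesic}]
Let $\tau\in\CC/\sqrt{-1}\,\mathbb Z$, $\sigma=\operatorname{Re}\tau$ and $q=\sigma(\sigma-1)$. All
functions of $\tau$ below depend only on $\sigma$. Put $\psi_-=\min\{\psi,0\}$, which equals
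$\psi$ or $0$.

\smallskip\noindent\emph{Construction.}
Take smooth bounded domains $\supp\psi\subset\Omega\Subset\Omega_1\Subset\Omega_2$ and smooth
nonnegative functions $\zeta_0,\zeta_1,\zeta_2$ on $M$ as follows. The function $\zeta_0$ is $0$ on
$\Omega$ and $1$ outside $\Omega_1$. The function $\zeta_1$ is $0$ on $\Omega_1$ and $1$ outside
$\Omega_2$. The function $\zeta_2$ is proper, vanishes near $\overline{\Omega_2}$, and has $1/4$ as a
regular value. Then $\mathcal D=\{q+\zeta_2<0\}$ is bounded with smooth boundary. Over a
neighborhood of $\overline{\Omega_2}$ it is the product $\{0<\sigma<1\}$.

Fix $0<\delta<1$ with $\omega_{\psi_-}-2\delta\,dd^c\zeta_0>0$, and let $C_0=1+\sup|\psi|$. Using a
regularized maximum with window smaller than $\delta/4$, set
\[
\underline\Phi=\widetilde\max\{-C_0\sigma,\ \psi-C_0(1-\sigma),\ \psi_--\delta\}+\delta q.
\]
Then $\omega+dd^c\underline\Phi>0$ and $\underline\Phi\geq\psi_--2\delta$. Also $\underline\Phi=0$ at $\sigma=0$,
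and $\underline\Phi=\psi$ at $\sigma=1$. For a small fixed $c>0$ and $0<\epsilon<1$, we can therefore solve
\[
\Theta_\epsilon^{n+1}=c\,(\epsilon+\zeta_1^{2n+2})\,\omega^n\wedge dd^cq,\qquad
\Theta_\epsilon=\omega+dd^c\Phi_\epsilon>0,\qquad\Phi_\epsilon=\underline\Phi\ \text{ on }\partial\mathcal D.
\]
The $C^1$ norm of $\Phi_\epsilon$ and the forms $\Theta_\epsilon$ are bounded independently of
$\epsilon$. Indeed, $\Phi_\epsilon$ lies between $\underline\Phi$ and the solution of a linear
Dirichlet problem with the same boundary values. The global gradient and Laplacian bounds
reduce to boundary bounds, with constants independent of the infimum of the right-hand side
\cite[\S3]{GL}. Given the gradient bound, the second order estimate at the boundary is local.
Over the complement of $\Omega_2$ the right-hand side is bounded below, and \cite[\S4]{GL} applies.
Near $\overline{\Omega_2}$ the boundary is flat, and the estimate needs no such lower bound
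\cite{Chen,Blo}.

Comparison over $\Omega_1$ gives $\Phi_\epsilon\geq\psi_--2\delta\zeta_0+C\epsilon q$, and convexity in
$\sigma$ gives $\Phi_\epsilon\leq\sigma\psi$ there. So a subsequence converges in $C^1$ on
$\overline\Omega\times[0,1]$ to a function $\Phi$ with $\psi_-\leq\Phi\leq\sigma\psi$. It vanishes over
$\Omega\setminus\supp\psi$, and we extend it by zero. The form $\Theta=\omega+dd^c\Phi\geq0$ satisfies
$\Theta^{n+1}=0$. Put $v=\partial_\sigma\Phi|_{\sigma=0}\leq\psi$. Since $E(\Phi_\sigma)$ is affine in
$\sigma$, we have $\int v=E(\psi)$.

The comparison principle over $\Omega$ gives $\Phi\geq\sigma\min\psi$, and $\Phi\geq U-a\sigma$ for
every $\omega$-psh $U\leq\min\{0,\psi+a\}$. This proves $v\geq\min\psi$ and one direction of (iii).
For the other direction take $U=\inf_\sigma(\Phi_\sigma+a\sigma)$, which is $\omega$-psh by
Kiselman's minimum principle.

\smallskip\noindent\emph{Convexity.}
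We adapt the arguments of \cite{BB,CLP}; for (i) compare \cite{Bern}. We work over $\Omega$, where
$\Theta_\epsilon$ has Ricci form $\rho$. Let $\omega_\sigma$ be the restriction of $\Theta_\epsilon$ to a
slice, and put $f=\log(\omega_\sigma^n/\omega^n)$. Up to an additive constant,
$f=\log|d\tau|^2_{\Theta_\epsilon}$. The Bochner formula for the holomorphic form $d\tau$ gives
\begin{equation}\label{bochner}
\tr_{\Theta_\epsilon}dd^cf\geq\tr_{\Theta_\epsilon}\rho-\tr_{\omega_\sigma}\rho\geq0,
\end{equation}
since the middle term is the Ricci curvature in the direction normal to the slice.

Fix $\sigma_0\in(0,1)$. Let $\Gamma(\sigma)\geq0$ be the Green function for which
$\int\Gamma\,dd^cJ=(1-\sigma_0)J(0)+\sigma_0J(1)-J(\sigma_0)$ for functions $J(\sigma)$. Let
$\chi\in C_c^\infty(\Omega)$ be nonnegative and equal to $1$ near $\supp\psi$. For Lipschitz functions
$g=g_\epsilon$ which are bounded uniformly in $\epsilon$, put $I(\sigma)=\int\chi g\,\omega_\sigma^n$.
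Integration by parts gives, as $\epsilon\to0$,
\begin{equation}\label{green}
\int\chi\Gamma\,dd^cg\wedge\Theta_\epsilon^n=(1-\sigma_0)I(0)+\sigma_0I(1)-I(\sigma_0)+o(1).
\end{equation}
Indeed, by the Cauchy-Schwarz inequality the terms containing derivatives of $\chi$ are at most
$C(X+\sqrt X)$, where $X$ is the mass of $\omega\wedge\Theta_\epsilon^n$ over $\supp d\chi$. This mass
tends to zero because $\Theta=\omega$ there.

First take $g=(f-\sigma A)_+$ with $A=\max\log F\geq0$. Then $I(0)=I(1)=0$, and the left side of
\eqref{green} is nonnegative by \eqref{bochner}. So $I(\sigma_0)\to0$, which gives
$\MA(\Phi_{\sigma_0})\leq e^{\sigma_0A}\omega^n$. Subtract $\omega^n$, divide by $\sigma_0$ and let
$\sigma_0\to0$. Since $\Phi_{\sigma_0}/\sigma_0\to v$ uniformly, we obtain (i).

Next take $g=\max\{f,-k\Phi_\epsilon-C_1\}$. Here $k\omega\geq\rho$ on $\Omega$, and $C_1$ is so large
that $g=f$ at $\sigma=0$ and $\sigma=1$. Where $f>g-1$, the metric $\omega_\sigma$ is uniformly
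equivalent to $\omega$. Applying \eqref{bochner} to the first entry of $g$, and
$dd^c(-k\Phi_\epsilon)=k\omega-k\Theta_\epsilon$ to the second, we get
\[
dd^cg\wedge\Theta_\epsilon^n\geq\rho\wedge\Theta_\epsilon^n-C\Theta_\epsilon^{n+1}.
\]
Moreover $I(0)=0$, $I(1)=\int F\log F$ and $I(\sigma_0)\geq\int\chi(e^f-1)\to0$. Integration along
$M$ takes $\rho\wedge\Theta^n$ to $dd^cE_\rho(\Phi_\sigma)$. So in the limit \eqref{green} gives
\[
\sigma_0E_\rho(\psi)-E_\rho(\Phi_{\sigma_0})\leq\sigma_0\int F\log F.
\]
Finally $E_\rho(\Phi_{\sigma_0})/\sigma_0\to n\int v\,\rho\wedge\omega^{n-1}=\int vS$ as
$\sigma_0\to0$. This proves (ii).
\end{proof}

\end{document}
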